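# Ground state energy of the dilute Fermi gas: Asymptotic expansion to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the ground state energy density of a three-dimensional Fermi gas has a low-density expansion to every order, in powers of the Fermi momentum and of its logarithm. The result holds for any number of spin states and any repulsive radial interaction of finite range, hard spheres included. No logarithm occurs before the fourth order, and the one at fourth order has the coefficient predicted by Efimov. A central ingredient is a bound on fermionic tree expansions in which the Lebesgue constant of the Fermi ball does not appear.

**Contents**

1. Introduction and main results
2. Preliminary computations
3. Cluster expansion at short distances
4. Asymptotics of the effective interaction
5. Integration near the Fermi surface
6. Energy of the gas
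7. The first logarithm

## 1 Introduction and main results

Let $N$ fermions with $q\ge1$ spin states move on a three-dimensional torus $\Lambda$ of side $L$. With $\hbar=2m=1$ their Hamiltonian is
$$H_N=\sum_{i=1}^N-\Delta_{x_i}+\sum_{i<j}v(x_i-x_j)\qquad\text{on }\textstyle\bigwedge^NL^2(\Lambda;\mathbb C^q).$$
The potential $v:\mathbb R^3\to[0,\infty]$ is measurable, radial and of finite range. The value $\infty$ is permitted, and $H_N$ is defined by its quadratic form on the $H^1$-functions of finite potential energy. The case $q=1$ is the spin-polarized gas. The energy density
$$e(\rho)=\lim_{L\to\infty,\ N/L^3\to\rho}L^{-3}\inf\operatorname{spec}H_N$$
exists and is convex [Rob71]. We are interested in its behaviour for small Fermi momentum $k_F=(6\pi^2\rho/q)^{1/3}$.

Formal calculations going back to Huang and Yang [HY57] and to Efimov and Amusia [Efi66; AE68] give
$$\begin{aligned}\frac{e(\rho)}{\rho k_F^2}={}&\frac35+\frac{2(q-1)}{3\pi}ak_F+\frac{4(q-1)}{35\pi^2}(11-2\log2)(ak_F)^2+c_3k_F^3\\&+\frac{16(q-1)(q-2)}{27\pi^3}(4\pi-3\sqrt3)(ak_F)^4\log k_F+\dots,\end{aligned}\tag{1.1}$$
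where $a$ is the $s$-wave scattering length. See [HF00], and [DZ19] for further terms when $q=1$. Such calculations presuppose that $e(\rho)$ has an expansion in powers of $k_F$ and $\log k_F$. We prove that it does, to all orders, and we verify the logarithmic term in (1.1).

Earlier rigorous results concern the first few terms. The term linear in $a$ is due to Lieb, Seiringer and Solovej [LSS05], see also [FGHP21]. Giacomelli, Hainzl, Nam and Seiringer [GHNS24; GHNS25] established the quadratic term for $q=2$ and $v\in L^2$. Related results at positive temperature and in two dimensions are in [CWZ25; HSS26]. For $q=1$ both of these terms vanish. In that case Lauritsen and Seiringer proved an upper bound through relative order $k_F^5$ [LS24a] and a lower bound through relative order $k_F^3$ [LS24b].

For bosons, the Lee–Huang–Yang correction is proved in [YY09; FS20; FS23; BBCOS26]. The bosonic counterpart of Efimov's term is Wu's logarithm [Wu59], which is obtained as an upper bound in [BOSS25].

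### 1.1 Precise statement of results

**Definition 1.1.** The *scattering length* $a$ is given by
$$4\pi a=\inf\Big\{\int_{\mathbb R^3}|\nabla f|^2+\tfrac12v|f|^2\ :\ f(x)\to1\text{ as }|x|\to\infty\Big\}.$$

**Theorem 1.2.** *Let $q\ge1$ and let $v:\mathbb R^3\to[0,\infty]$ be measurable, radial and of finite range. There are real numbers $c_{n,m}$, depending only on $v$ and $q$, such that for every $M\ge1$, as $\rho\to0$,*
$$e(\rho)=\rho k_F^2\Big[\frac35+\sum_{n=1}^M\sum_{m=0}^{n-1}c_{n,m}\,k_F^n(\log k_F)^m+O\big(k_F^{M+1}|\log k_F|^M\big)\Big].$$

**Theorem 1.3 (Efimov's logarithm).** *All $c_{n,m}$ with $n\le4$ and $m\ge1$ vanish, except that*
$$c_{4,1}=\frac{16}{27\pi^3}(4\pi-3\sqrt3)(q-1)(q-2)\,a^4 .$$

Upper and lower bounds are obtained together, by computing the pressure at a temperature that is a large power of $k_F$. The proof has three parts.

1. A cluster expansion over Brownian paths replaces $v$ by a small effective interaction on the length scale $k_F^{-1}$ (Section 3).
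2. A change of scale acts on this interaction by an analytic map. The resulting recursion yields an expansion in powers and logarithms (Section 4).
3. After a shift of the chemical potential, the pressure is analytic in the effective interaction down to temperatures that are an arbitrary power of its size (Section 5).

**Remark 1.4 (The coefficients).** The proof constructs each $c_{n,m}$ as a limit of finite-order perturbation theory, with vertices determined by few-body heat kernels. The results quoted above identify the first coefficients. We evaluate only those in Theorem 1.3, and we do not claim that the series converges.

**Remark 1.5 (Relation to earlier methods).** Part 1 uses path integrals as in [Gin65] and the polymer expansion [KP86]. Part 2 is a Poincaré–Dulac argument. The idea that logarithms come from resonances in a renormalization flow is found in [Weg72], and for this gas in [HF00].

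Part 3 follows the multiscale scheme of [BG90; FT90]. In two dimensions this scheme was made convergent by a decomposition into angular sectors [DR00; BGM06]. In three dimensions, [MR95] treats a single scale and [DMR01] the contributions that need no renormalization. The difficulty is that functions cut off near a sphere have Fourier transforms of large $L^1$-norm. The same fact led to the Fermi polyhedron of [LS24a]. Lemma 5.3 replaces these $L^1$-norms by operator norms on weighted $L^2$-spaces. It uses the inequality $\|B\|^2\le\|B^*B+BB^*\|$ for odd fermionic polynomials, a device also used in [Chr24].

Section 2 collects notation and standard tools. Theorem 1.2 is proved in Section 6 and Theorem 1.3 in Section 7.

## 2 Preliminary computations

**Notation 2.1.**

- The unit of length is such that $v(x)=0$ for $|x|>1$. We set $v_\varepsilon=\varepsilon^{-2}v(\cdot/\varepsilon)$.
- Constants $C,c$ may depend on $q$ and on fixed parameters such as $M,J,r$, but not on $\varepsilon,\beta,L$.
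- The inverse temperature $\beta$ and the side $L$ are integers, with $L\ge\beta\ge10$.
- We write $\mathbf x=(t,x)\in\mathbb Z\times\mathbb R^3$ and $p=(\omega,k)\in[-\pi,\pi]\times\mathbb R^3$. A function $\Gamma(p)$ is identified with the convolution kernel $(2\pi)^{-4}\int e^{ip\cdot\mathbf x}\Gamma(p)\,dp$.
- Sums and products over $p$ are restricted to $e^{i\beta\omega}=-1$ and $k\in\frac{2\pi}L\mathbb Z^3$.

### 2.1 The pressure

Define $F$ by
$$\mu^{5/2}F(\sqrt\mu)=\sup_\rho\,(\mu\rho-e(\rho)).\tag{2.1}$$
We keep $\mu$ close to $1$ and shrink the potential instead. Let $H^\varepsilon$ be the Fock space Hamiltonian with potential $v_\varepsilon$, and let $Z=\operatorname{Tr}e^{-\beta(H^\varepsilon-\mu\mathcal N)}$.

By scaling, the lowest eigenvalue $\mathcal E\le0$ of $H^\varepsilon-\mu\mathcal N$ satisfies $-\mathcal E/L^3\to\mu^{5/2}F(\varepsilon\sqrt\mu)$. Moreover $1\le e^{\beta\mathcal E}Z\le\operatorname{Tr}e^{-(H^\varepsilon-\mu\mathcal N)}$, and the last trace is at most that of the ideal gas. Hence, for $0<\mu\le2$,
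$$\limsup_{L\to\infty}\Big|\frac{\log Z}{\beta L^3}-\mu^{5/2}F(\varepsilon\sqrt\mu)\Big|\le\frac C\beta.\tag{2.2}$$

Our approximations to $F$ will have coefficients depending on $\beta$. The following lemma shows that these converge.

**Lemma 2.2.** *Fix $M,M'\in\mathbb N$. Suppose that for each small $s_0>0$ there is a linear combination $T_{s_0}$ of the functions $s^j(\log s)^m$, $0\le j,m\le M'$, with $|F-T_{s_0}|\le Cs_0^M$ on $[s_0,4s_0]$. Then the coefficients with $j<M$ have limits $F_{j,m}$ along $s_0=2^{-k}$, and*
$$F(s)=\sum_{j<M}\sum_mF_{j,m}s^j(\log s)^m+O(s^{M-1/2}).$$

*Proof.* The approximations for $s_0=2^{-k}$ and $s_0=2^{-k-1}$ differ by $O(2^{-kM})$ on $[2^{-k},2^{1-k}]$. Rescale this interval to $[1,2]$, where the functions $s^j(\log s)^m$ are linearly independent. It follows that the coefficients with power $s^j$ differ by $O(2^{-k(M-j)}k^{M'})$. For $j<M$ sum these differences from $k$ to $\infty$. For $j\ge M$ sum them up to $k$. In both cases the resulting error on $[2^{-k},2^{1-k}]$ is $O(2^{-kM}k^{2M'+1})$. ∎

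### 2.2 Grassmann integrals

We use Grassmann fields $\psi_\sigma(\mathbf x),\bar\psi_\sigma(\mathbf x)$, $1\le\sigma\le q$, and write $\psi_t=\psi(t,\cdot)$. As an argument of a function, $\psi$ stands for both kinds of field.

**Definition 2.3.** An *interaction* $V$ is a translation invariant, $U(q)$-invariant series in the fields, given by antisymmetric kernels $V_n$ on $(\mathbb Z\times\mathbb R^3)^n$. Its norms are
$$\|V\|_{h,r}=\sum_nh^n\int|V_n|\,(1+\operatorname{diam}\{\mathbf x_1,\dots,\mathbf x_n\})^r.\tag{2.3}$$
Here $\mathbf x_1$ is fixed, and all other variables and indices are summed or integrated. The term $n=0$ is a constant per unit volume. We call $V$ *isotropic* if it is $O(3)$-invariant.

In finite volume the fields are $L$-periodic in $x$ and $\beta$-antiperiodic in $t$, and $\mathbf x_1$ runs over one period. Series with $\sum_nh^n\|V_n\|_{L^1}<\infty$ then form a Banach algebra, whose even part is commutative.

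We denote by $\mathbb E_\Gamma$ the Gaussian integral with $\mathbb E_\Gamma\psi_\sigma(\mathbf x)\bar\psi_{\sigma'}(\mathbf x')=\delta_{\sigma\sigma'}\Gamma(\mathbf x,\mathbf x')$. In finite volume $\Gamma$ is (anti)periodized. In $\mathbb E_\Gamma W(\psi+\zeta)$ only $\zeta$ is integrated. Covariances add under successive integrations, and
$$\mathbb E_\Gamma\big[e^{\bar\psi\Sigma\psi}W\big]=\prod_p(1-\Gamma(p)\Sigma(p))^q\ \mathbb E_{\Gamma/(1-\Gamma\Sigma)}W.\tag{2.4}$$

We need the Brydges–Battle–Federbush formula, see [GMR21, Appendix D] or [SW00].

**Lemma 2.4.** *Let $W_1,\dots,W_s$ be even monomials of total degree $n$. The joint cumulant of the $W_a(\psi+\zeta)$ under $\mathbb E_\Gamma$ is a sum of at most $s!\,8^n$ terms*
$$\pm\prod_{\rm tree\ edges}\Gamma\ \int dP\,\det\big[(e_{a(i)}\cdot e_{a(j)})\,\delta_{\sigma_i\sigma_j}\Gamma(\mathbf x_i,\mathbf x_j)\big]\prod_{\rm external}\psi.\tag{2.5}$$
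*In each term, $s-1$ pairs of fields form edges that connect the monomials to a tree, and some fields are external. The remaining "loop" fields label the rows and columns of the determinant, the field $i$ belonging to $W_{a(i)}$. The probability measure $P$ on real unit vectors $e_1,\dots,e_s$ does not depend on $\Gamma$ or on the positions.*

To check the number of terms, let $n_a=\deg W_a$ and $s\ge2$. There are $(s-2)!/\prod(d_a-1)!$ trees with degrees $d_a$. For each there are at most $\prod n_a!/(n_a-d_a)!$ choices of tree fields and $2^n$ choices of external fields. Summing over the $d_a$ gives at most $s!\prod n_a4^{n_a}\le s!\,8^n$.

We say that $\Gamma$ has *Gram constant* $\gamma$ if $\Gamma(\mathbf x,\mathbf x')=\langle\overline{f(\mathbf x)},g(\mathbf x')\rangle$ for vectors of norm at most $\gamma$ in some $L^2$-space. The determinant in (2.5) is then bounded by one factor $\gamma$ per loop field. If also $\int|\Gamma|(1+|\mathbf x-\mathbf x'|)^r\le\alpha$ in either variable, integration along the tree gives, for $h\ge\gamma$,
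$$\frac1{s!}\big\|\text{cumulant of }V_1,\dots,V_s\big\|_{h,r}\le(\alpha h^{-2})^{s-1}\prod_a\|V_a\|_{8h,r}.\tag{2.6}$$

## 3 Cluster expansion at short distances

For use in Section 7, we allow $v$ to have a bounded imaginary part in this section and the next. *In these two sections no constant depends on $v$.*

Put $A=e^\Delta$, $z=e^\mu$ and
$$\phi(p)=ze^{-2i\omega-k^2/2},\qquad E(p)=1-ze^{-i\omega-k^2}.\tag{3.1}$$
The *duration* of a monomial with fields $\psi$ at times $t_1,\dots,t_m$ and fields $\bar\psi$ at times $\bar t_1,\dots,\bar t_m$ is $\sum_i(\bar t_i-t_i+1)$.

**Proposition 3.1.** *For small $\varepsilon$ there are isotropic interactions $V^{(\ell)}_\varepsilon$, $\ell\ge2$, independent of $z,\beta,L$ and real if $v$ is real, with the following properties.*

*(a) The monomials of $V_\varepsilon^{(\ell)}$ have duration $\ell$ and degree between $4$ and $2\ell$. For every $r$, $\|V_\varepsilon^{(\ell)}\|_{1,r}\le C_r\varepsilon^{\ell/40}$.*

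*(b) For real $v$ and $0<\mu\le2$,*
$$Z=\prod_pE(p)^q\ \mathbb E_{\phi/E}\exp\sum_\ell z^\ell\big(V_\varepsilon^{(\ell)}+\tilde V^{(\ell)}\big),\tag{3.2}$$
*where the interactions $\tilde V^{(\ell)}$ have degree at most $2\ell$ and satisfy $\|\tilde V^{(\ell)}\|_{1,r}\le C_re^{-c\beta}\varepsilon^{\ell/40}$.*

### 3.1 One time step

Let $dW$ be the measure on Brownian paths $\eta:[0,1]\to\Lambda$ with generator $\Delta$ and Lebesgue distributed starting point. For a set $I$ of paths let $\mathcal U_I=\sum_{i<j\in I}\int_0^1v_\varepsilon(\eta_i-\eta_j)\,dt$. By the Feynman–Kac formula and inclusion–exclusion, the coherent state kernel of $z^{\mathcal N}e^{-H^\varepsilon}$ is $e^{z\bar\psi A\psi}G(\psi)$, where
$$G=\sum_{n\ge0}\frac{z^n}{n!}\int\Phi\,\prod_{i=1}^n\bar\psi(\eta_i(1))\cdot\psi(\eta_i(0))\,dW(\eta_i),\qquad\Phi=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}e^{-\mathcal U_I}.\tag{3.3}$$
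Two paths *collide* if they are within distance $\varepsilon$ at some time. We have $|\Phi|\le2^n$, and $\Phi$ factorizes over groups of paths that do not collide with each other. It vanishes if some path has no collision.

Pave space with unit cubes, and call two cubes adjacent if their closures meet. Let $Y(\eta)$ be the set of cubes in which $\eta$ spends positive time. This set is connected and almost surely contains the cubes of both endpoints. Let $G_n(X)$ be the part of (3.3) with $n$ paths and $\bigcup_iY(\eta_i)=X$. Then $G(X)=\sum_nG_n(X)$ depends only on the fields in $X$ and factorizes over the components of $X$.

Choose an orthonormal basis of $L^2(Q;\mathbb C^q)$ for each cube $Q$. Write $|\cdot|_2$ for the $\ell^2$-norm of the coefficients of a Grassmann series in this basis.

**Lemma 3.2.** *Let $\kappa>0$. If $\varepsilon$ is small enough and $|z|\le\varepsilon^{-1/40}$, then $\sum_n2^n|G_n(X)|_2\le e^{-\kappa|X|}$ for all $X$. The same holds with $\Lambda$ replaced by $\mathbb R^3$.*

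*Proof.* Let $\mathcal S_\varrho$ be the $\varrho$-neighbourhood of a Brownian path run for time at most $2$. For every $\kappa'$,
$$\sup_{0<\varrho\le2}\mathbf E\,e^{\kappa'|\mathcal S_\varrho|/\varrho}<\infty.\tag{3.4}$$
Indeed $|\mathcal S_\varrho|\le C\varrho^3(1+N_\varrho)$, where $N_\varrho$ counts the successive displacements by $\varrho$. Let $\tau$ be the exit time from a ball of radius $2$. The Chebyshev and Jensen inequalities give $\mathbf P(N_\varrho\ge n)\le e^{2u}(\mathbf Ee^{-u\tau})^{n\varrho^2/4}$ for $u>0$, and $\mathbf Ee^{-u\tau}\to0$ as $u\to\infty$.

The *type* of a path consists of $Y(\eta)$ and its initial and final cubes. There are at most $C^y$ types with $|Y|=y$ and a given initial or final cube. Fix the number $n_\alpha$ of paths of each type $\alpha$. Put $\mathcal Y=\sum_i|Y(\eta_i)|$, and let $m_Q$ and $m'_Q$ count the paths starting and ending in $Q$. The multinomial theorem gives $\prod m_Q!\le C^{\mathcal Y}\prod n_\alpha!$, and likewise for $m_Q'$.

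Let $K$ be the $n$-body operator whose kernel is the integral of $\Phi$ over paths of these types. Let $\Pi$ antisymmetrize the particles starting in a common cube. The exterior product of $m$ factors has norm $\sqrt{m!}$ as a map on the tensor product. So the contribution to $|G_n(X)|_2$ is at most
$$|z|^n\,\frac{\prod_Q(m_Q!\,m_Q'!)^{1/2}}{\prod_\alpha n_\alpha!}\,\|K\Pi\|_{\rm HS}\le|z|^nC^{\mathcal Y}\|K\Pi\|_{\rm HS}.\tag{3.5}$$
We estimate the last norm in two ways.

*The Pauli principle.* Write the condition $Y(\eta)=Y$ as an alternating sum of conditions $Y(\eta)\subset Y'$ with $Y'\subset Y$, and expand $\Phi$. Then $K$ is a sum of at most $C^{\mathcal Y}$ terms $\pm e^{-H'}$ between indicator functions. In $H'$ each particle is confined to its set $Y'$, and the particles in $I$ interact.

Group the particles by type, by $Y'$ and by membership in $I$. Let $n_\gamma$ be the sizes of the groups and $\Pi'$ the antisymmetrization within groups. Then $\Pi=\Pi'\Pi$, and $\Pi'$ commutes with $H'$ and with the indicators. Since $\operatorname{Re}v\ge0$, Trotter's formula and Hölder's inequality allow us to drop the interaction in $\|e^{-H'}\Pi'\|_{\rm HS}$. The confined heat kernel has trace at most $C|Y'|$, so $\|e^{-H'}\Pi'\|_{\rm HS}^2\le C^{\mathcal Y}/\prod n_\gamma!$. The multinomial theorem now yields
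$$\|K\Pi\|_{\rm HS}\le C^{\mathcal Y}\prod_Q(m_Q!)^{-1/2}.\tag{3.6}$$

*Collisions.* Start independent paths uniformly in their initial cubes. Since the heat kernel at time $1$ is bounded,
$$\|K\|_{\rm HS}^2\le C^n\,\mathbf P(\text{the types are as prescribed and every path has a collision}).\tag{3.7}$$
As $|Y(\eta)|\le|\mathcal S_2|$, (3.4) bounds the right side by $C_{\kappa'}^ne^{-\kappa'\mathcal Y}$ for any $\kappa'$.

We claim that also $\|K\Pi\|_{\rm HS}\le C^{\mathcal Y}\varepsilon^{n/16}$. Call $Q$ dense if $m_Q>\varepsilon^{-1/2}$. If at least $n/4$ paths start in dense cubes, the claim follows from (3.6).

Otherwise, two-colour a spanning forest of the collision graph. This gives a set $I$ of at least $n/4$ paths, none starting in a dense cube, each of which collides with a path outside $I$. Fix $I$ and condition on the other paths. The collision events for $i\in I$ are then independent. Integrating over the starting points, their probabilities $\pi_i$ satisfy
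$$\sum_{i\in I}\pi_i\le\varepsilon^{-1/2}\sum_{j\notin I}\mathbf E'|\mathcal S_\varepsilon(\eta_j-\eta')|,$$
where $\mathbf E'$ averages over an independent path $\eta'$. Moreover $\prod\pi_i\le\varepsilon^{|I|/2}\exp(\varepsilon^{-1/2}\sum\pi_i)$. By Jensen's inequality and (3.4), the expectation of this product is at most $C^n\varepsilon^{n/8}$. Summing over $I$ and using (3.7) proves the claim.

By the geometric mean of the two bounds, (3.5) is at most $(C_{\kappa'}|z|\varepsilon^{1/32})^ne^{-2\kappa'\mathcal Y}$ for any $\kappa'$. Take $\kappa'\ge\kappa+1$ large, and then $\varepsilon$ so small that $2C_{\kappa'}|z|\varepsilon^{1/32}\le1$. Since $\mathcal Y\ge|X|$, the sum over all $(n_\alpha)$ is at most
$$e^{-\kappa'|X|}\prod_{\alpha:\,Y_\alpha\subset X}\big(1-e^{-\kappa'|Y_\alpha|}\big)^{-1}\le e^{-\kappa|X|}.\qquad∎$$

### 3.2 Many time steps (proof of Proposition 3.1)

Let $S=e^{-i\omega}$, which has kernel $\delta_{t,t'+1}\delta(x-x')$. The coherent state formula for the trace reads $Z=\mathbb E_S\prod_te^{z\bar\psi_tA\psi_t}G(\psi_t)$. By (2.4) the quadratic terms change the covariance to $S/E=S+A^{1/4}(\phi/E)A^{1/4}$. Thus
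$$Z=\prod_pE(p)^q\ \mathbb E_{\phi/E}\,\mathcal G(A^{1/4}\psi),\qquad\mathcal G(\psi)=\mathbb E_S\prod_tG(\psi_t+\zeta_t).\tag{3.8}$$

To justify this, let $\mathbf X=\bigcup_t\{t\}\times X_t$ and $\mathcal G(\mathbf X)=\mathbb E_S\prod_tG(X_t)(\psi_t+\zeta_t)$. The substitution $\psi\to\psi+\zeta$ multiplies $|G_n|_2$ by $2^n$. The integration pairs each basis monomial in $\bar\zeta_t$ with the same monomial in $\zeta_{t+1}$. A trace of two or more matrices is bounded by the product of their Hilbert–Schmidt norms, so Lemma 3.2 gives
$$|\mathcal G(\mathbf X)|_2\le e^{-\kappa|\mathbf X|}.\tag{3.9}$$

Now compress $z^{\mathcal N}e^{-H^\varepsilon}$ to the Fock space over finitely many basis vectors, where the computation above is algebraic. As the number of vectors grows, the trace converges, the compression of $A$ converges in trace norm, and $\mathcal G$ converges in $|\cdot|_2$. This proves (3.8), because $\mathbb E_\Gamma W$ is jointly continuous in $\|\Gamma\|_{\rm HS}$ and $|W|_2$. Indeed, the squared minors of $\Gamma$ sum to $\det(1+\Gamma^*\Gamma)$.

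Next we pass to $L^1$-norms. For the basis vectors $e_i$ of a cube with centre $x_Q$, put $\lambda_i=\|e^{|x-x_Q|}A^{1/4}e_i\|_1$. The Cauchy–Schwarz and Bessel inequalities give $\sum\lambda_i^2\le C$. Hence the kernels of $\mathcal G(\mathbf X)(A^{1/4}\psi)$, with these exponential weights, have total $L^1$-norm at most
$$|\mathcal G(\mathbf X)|_2\prod_{\text{generators in }\mathbf X}(1+\lambda_i^2)^{1/2}\le e^{-(\kappa-C)|\mathbf X|}.$$

The quantity $\mathcal G(\mathbf X)$ factorizes over the components of $\mathbf X$ in the four-dimensional lattice. So $\mathcal G(A^{1/4}\psi)$ is a polymer partition function in a commutative Banach algebra. For large $\kappa$, by [KP86], its logarithm is an absolutely convergent sum over clusters $(\mathbf X_1,\dots,\mathbf X_n)$. The sum of the norms of the clusters containing a given site is at most $1$, even with an additional factor $e^{\sum|\mathbf X_i|}$. This factor and the weights above dominate every power of the diameter.

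Let $\sum_\ell z^\ell V_\varepsilon^{(\ell)}$ be the same sum over clusters on $\mathbb Z\times\mathbb R^3$. As a formal series in $z$ it is the logarithm of $\mathcal G(A^{1/4}\psi)$ on $\mathbb Z\times\mathbb R^3$. The kernels of the latter at order $z^\ell$ are absolutely convergent integrals over $\ell$ paths, which $S$ joins into chains leading from a field $\psi$ to a field $\bar\psi$.

This description does not involve the cubes, so $V_\varepsilon^{(\ell)}$ is an isotropic interaction. Its duration is $\ell$. There are at least two chains, since every occupied time step contains at least two paths. Cauchy's estimate on $|z|=\varepsilon^{-1/40}$ completes the proof of (a).

Clusters of total size less than $\beta/4$ are the same in finite and infinite volume, up to periodization. The others contribute $O(e^{-c\beta})$ per unit volume. The difference of the two logarithms is translation and $U(q)$-invariant. Placing all $\mathbf x_i-\mathbf x_1$ in the centred fundamental domain and antisymmetrizing represents it by an interaction. Cauchy's estimate gives (b). ∎

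**Remark 3.3.** The kernels of $V_\varepsilon^{(\ell)}$ are polynomials in matrix elements, between Gaussians, of products of heat operators for at most $\ell$ distinguishable particles. For fixed $\ell$ they are therefore uniformly bounded, and they are pointwise continuous in $\varepsilon>0$.

## 4 Asymptotics of the effective interaction

Let $V_\varepsilon=\sum_\ell V_\varepsilon^{(\ell)}$. We shall also need the three-body contact interaction
$$O_3=\frac1{3!}\sum_t\int_0^1du\int dx\,\big[(A^{5/4-u}\bar\psi_t)(x)\cdot(A^{1/4+u}\psi_t)(x)\big]^3,\tag{4.1}$$
which vanishes if $q\le2$.

**Proposition 4.1.** *There are isotropic interactions $V_{j,m}$ such that, for all $M$ and $r$ and for small $\varepsilon$,*
$$\Big\|V_\varepsilon-\sum_{j=1}^M\sum_{m=0}^{j-1}\varepsilon^j(\log\varepsilon)^mV_{j,m}\Big\|_{1,r}\le C\varepsilon^{M+1/2}.\tag{4.2}$$
*The part $V_{j,m}^{(\ell)}$ of duration $\ell$ vanishes for $\ell>40j$.*

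### 4.1 Change of scale

Group the time steps into blocks of length $b\in\mathbb N$. For $t=bn+t'$ with $0\le t'<b$ put
$$(I_b\psi)_t(x)=b^{-3/4}\big(A^{t'/b+(b-1)/(4b)}\psi_n\big)(x/\sqrt b).$$
Define $I_b\bar\psi$ in the same way, with $b-1-t'$ in place of $t'$. Let $\Gamma^\infty(t,t')=A^{t-t'-3/2}$ for $t-t'\ge2$ and zero otherwise. Let $\Gamma^b$ be its restriction to times in equal or neighbouring blocks.

The Fourier transform of $\Gamma^\infty$ is $\phi/E$ at $z=1$, which is integrable. For block indices $n,n'$ the restriction is multiplication by $\langle e_n,e_{n'}+e_{n'+1}\rangle$, with orthonormal vectors $e_n$. So all $\Gamma^b$, $b\le\infty$, have a common Gram constant $\gamma\ge1$.

Fix $r$ and $h=8\gamma$. Let $\mathcal B$ be the Banach space of isotropic interactions containing only terms of degree at least $4$, with norm $\|\cdot\|_{h,r}$. Define, by the series of cumulants,
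$$\mathcal R_b(V)=\text{the part of degree}\ge4\text{ of }\ \log\mathbb E_{\Gamma^b}\,e^{V(I_b\psi+\zeta)}.\tag{4.3}$$
The substitution $I_b$ costs $Cb^{5/2}$ overall and $C_rb^{-3/4}$ per field. By the estimate (2.6), for each large $b$ the map $\mathcal R_b$ is analytic near $0$ in $\mathcal B$. Let $\mathcal L_b$ be its linear part. Adding heat times shows that $I_{bb'}=I_bI_{b'}$ and $\Gamma^{bb'}=\Gamma^b+I_b\Gamma^{b'}I_b^T$. Hence $\mathcal L_b^k=\mathcal L_{b^k}$.

For small $\varepsilon$ we have
$$V_{\varepsilon/\sqrt b}=\mathcal R_b(V_\varepsilon).\tag{4.4}$$
Indeed, $e^{-H^{\varepsilon/\sqrt b}}$ is a dilation of $(e^{-H^\varepsilon})^b$. Composing $b$ coherent state kernels shows that the function $G$ of the latter operator is
$$\mathbb E_{\Gamma'}\prod_{t=0}^{b-1}G\big(A^{b-1-t}\bar\psi+\bar\zeta_t,\ A^t\psi+\zeta_t\big),\qquad\Gamma'(t,t')=A^{t-t'-1}1_{t>t'}.$$
Forming $\mathcal G$ as in (3.8) adds the contractions $A^{t-t'-1}$ between neighbouring blocks. The total covariance is then $S+A^{1/4}\Gamma^bA^{1/4}$. After smoothing and dilation, the external fields enter as $A^{1/4}I_b\psi$. This proves (4.4) for the terms of each fixed duration. Only finitely many cumulants contribute to these terms, since contractions with $\Gamma^b$ increase the duration.

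**Lemma 4.2.** *If $r\ge M+6$, there are bounded operators $P_j$ on $\mathcal B$ such that, in operator norm,*
$$\mathcal L_b=\sum_{j=1}^Mb^{-j/2}P_j+O(b^{-(M+1)/2})\qquad(b\to\infty).$$
*Moreover $P_2=0$, the range of $P_3$ consists of quartic interactions, and the range of $P_4$ lies in $\mathbb CO_3$.*

We prove the lemma in Section 4.2.

*Proof of Proposition 4.1.* We may assume $r\ge M+6$. Fix a large $b$ and put $\tau=b^{-1/2}$. Let $y_k=V_{\varepsilon\tau^k}$ with $\varepsilon\in(\tau\varepsilon_0,\varepsilon_0]$ and $\varepsilon_0$ small. With $\mathcal Q=\mathcal R_b-\mathcal L_b$, equation (4.4) gives
$$y_k=\mathcal L_b^ky_0+\sum_{i<k}\mathcal L_b^{k-1-i}\mathcal Q(y_i),\qquad\mathcal L_b^k=\sum_{j=1}^M\tau^{jk}P_j+O(\tau^{(M+1)k}).\tag{4.5}$$

Say that a sequence has an expansion to order $\kappa\notin\mathbb Z$ if it equals $\sum_{1\le j<\kappa}\tau^{jk}Q_j(k)+O(\tau^{\kappa k})$ with polynomials $Q_j$ of degree less than $j$. By Proposition 3.1(a), $y_k$ has an expansion to order $1/20$.

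Suppose it has one to order $\kappa$, and let $\kappa'\le\min\{\kappa+\frac1{20},M+\frac12\}$ be non-integer. Since $\mathcal Q$ vanishes to second order, $\mathcal Q(y_k)$ has an expansion to order $\kappa'$, with polynomials of degree at most $j-2$. The convolution in (4.5) is evaluated by three rules.

- For $j\ne j'$, the convolution of $\tau^{jk}$ and $\tau^{j'k}k^m$ is a combination of $\tau^{jk}$ and $\tau^{j'k}k^{m'}$ with $m'\le m$.
- For $j=j'$ it is $\tau^{jk}$ times a polynomial of degree $m+1$.
- For $j<\kappa'$, the convolution of $\tau^{jk}k^m$ with a sequence that is $O(\tau^{\kappa'k})$ is $\tau^{jk}$ times a polynomial of degree at most $m$, up to $O(\tau^{\kappa'k})$. To see this, extend the sum to infinity.

All other terms are $O(\tau^{\kappa'k})$. So $y_k$ has an expansion to order $\kappa'$, and after finitely many steps to order $M+\frac12$. The bounds are uniform in the starting value $\varepsilon$. This gives (4.2) with coefficients that are bounded functions of $\log\varepsilon$ of period $\frac12\log b$.

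To see that they are constant, repeat the argument with $b+1$. Treat the terms in order of decreasing size, and suppose that the earlier coefficients are constant and agree. The next coefficients $u$ and $u'$ in the two expansions satisfy $u-u'\to0$ at $-\infty$. Translating by multiples of the period of $u$ shows that $u$ also has the period of $u'$. These periods are incommensurable. By Remark 3.3, $u$ is continuous when tested against compactly supported continuous functions, since it is a locally uniform limit of such functions of $\log\varepsilon$. Thus $u=u'$ is constant.

The statement about durations follows by comparing (4.2) with Proposition 3.1(a). ∎

**Remark 4.3.** Only the second rule raises the degree. Hence, if (4.2) has no logarithms before order $j$, then $V_{j,1}\in\operatorname{ran}P_j$ and $V_{j,m}=0$ for $m\ge2$.

### 4.2 The linearized map (proof of Lemma 4.2)

Consider a monomial of degree $n$ and diameter $D$, summed over its translates. Under $\mathcal L_b$ it gives at most $2^n$ terms. Each has $2m\ge4$ remaining fields and a determinant bounded by $\gamma^{n-2m}$. It suffices to expand each term with an error of norm at most $C\gamma^n(1+D)^rb^{-(M+1)/2}$.

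The whole term has norm at most
$$Cb^{5/2}\gamma^{n-2m}\big(C_rhb^{-3/4}\big)^{2m}(1+D/\sqrt b)^r.$$
This is an admissible error if $m>M+2$ or $D\ge\sqrt b/100$. In the remaining case $\Gamma^b=\Gamma^\infty$ in the determinant, which is therefore independent of $b$.

Let the remaining fields sit at $(t_i,x_i)$, with $0=t_1\le\dots\le t_{2m}$ and $x_1=0$. Summing over translations by $b\mathbb Z\times\mathbb R^3$ gives a translation invariant expression in the new fields. It remains to sum over the time shifts $-t_{2m}\le t_0<b-t_{2m}$. The points $-t_i$ cut this range into intervals on which all $\lfloor(t_0+t_i)/b\rfloor$ are constant.

On each interval the summand is $b^{3/2-3m/2}$ times one of finitely many functions of $t_0/b$, $t_i/b$, $x_i/\sqrt b$ and $1/b$. These functions are smooth in the norm (2.3), because all heat times exceed $1/8$. By the Euler–Maclaurin formula the sum is $b^{5/2-3m/2}$ times a smooth function of $(t_i/b,\,x_i/\sqrt b,\,1/b)$, up to $O(b^{-M-1})$.

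Now use Taylor's theorem. The term $(t/b)^\alpha(x/\sqrt b)^{\alpha'}b^{-l}$ has order $b^{-j/2}$, where
$$j=3m-5+2|\alpha|+|\alpha'|+2l\ge1.\tag{4.6}$$
Its coefficient is at most $C\gamma^n(1+D)^j$, and the remainder after $j=M$ is admissible. These coefficients define $P_j$. We use the same definition for $D\ge\sqrt b/100$, where each $b^{-j/2}P_j$ is itself an admissible error.

On an isotropic interaction the terms with odd $|\alpha'|$ integrate to zero. By (4.6) this leaves nothing for $j=2$, and only $m=2$ for $j=3$. For $j=4$ only the leading term with $m=3$ remains. By $U(q)$-invariance it is a multiple of (4.1). ∎

## 5 Integration near the Fermi surface

Fix $J\in\mathbb N$, and put $\theta=\beta^{-1/J}$ and $r=10J+2$. Throughout this section $\beta$ is large, depending on $J$. We write $\mu=1+\nu$ in (3.1).

**Proposition 5.1.** *Let $U(g,\nu)$ be isotropic interactions, analytic for $g$ in the unit polydisc of some $\mathbb C^d$ and $|\nu|<\frac12$, and real for real arguments. Assume $U(0,\nu)=0$ and $\|U(g,\nu)\|_{\theta^{-5},r}\le1$.*

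*Then there are analytic functions $\nu(g)$ and $\mathcal P(g)$ on the polydisc, real for real $g$, with $\nu(0)=0$, $|\nu|\le\theta$ and $|\mathcal P|\le C$, such that the following holds. If $g$ is real, $\mu=1+\nu(g)$, and $\tilde U_L$ are interactions with $\|\tilde U_L\|_{\theta^{-5},r}\le\beta^{-3J-3}$, then*
$$\limsup_{L\to\infty}\bigg|\frac1{\beta L^3}\log\Big|\prod_pE(p)^q\ \mathbb E_{\phi/E}\,e^{U(g,\nu(g))+\tilde U_L}\Big|-\mathcal P(g)\bigg|\le\frac1\beta.\tag{5.1}$$

The main estimate concerns the spatial integrals in (2.5).

**Definition 5.2.** Let $R\ge2$ and $w_y(x)=\min\{1+|x-y|,R\}^{1/2}$.

- A *line* is a function $K$ on $\mathbb R^3$, supported in a cube of side $R$, with $|K|\le1$ and $\|w_0K\|_2\le1$, such that convolution with $K$ is a contraction on $L^2(dx)$ and on $L^2(w_0^2dx)$.
- A *leg* is a Hilbert space valued function $f$ on $\mathbb R^3$ with $\|f(x)\|\le1$, such that $\|\int\varphi f\|\le\|w_y\varphi\|_2$ for all $y$ and all $\varphi$ supported in a cube of side $R^2$.

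If $K$ is a line, so are $K(-x)$ and $e^{ik\cdot x}K(x)$.

A *decorated tree* is a finite tree in which each vertex $u$ has a position $x_u$ and a positive even number of *slots*. The slots sit at fixed offsets from $x_u$, at mutual distance at most $D_u$. Each edge occupies one slot at either end and carries a line, evaluated at the difference of the two slot positions. Every other slot is either *free* or carries a leg, evaluated at the slot position.

The legs form two lists $f_1,\dots,f_d$ and $g_1,\dots,g_d$ with values in a common $L^2$-space $\mathcal H$, and $\langle\overline{f_i(x)},g_j(x')\rangle$ depends only on $x-x'$. The *value* of the tree is
$$\mathcal I=\int\prod_{\rm edges}K\ \det\big[\langle\bar f_i,g_j\rangle\big]\prod_{u\ne u_0}dx_u.$$
It does not depend on the choice or the position of the root $u_0$.

**Lemma 5.3.** *Let $\kappa>0$ and $R\ge R_0(\kappa)$. A decorated tree with $n$ slots, of which $n_e\le2$ are free, satisfies*
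$$|\mathcal I|\le R^{\kappa n}\prod_u(1+D_u).$$
*For general $n_e$ the same holds with an additional factor $R^{4n_e}$.*

The proof is given in Section 5.2. From now on $R=\beta^2$.

### 5.1 Multiscale expansion (proof of Proposition 5.1)

Let $\Theta(p)=i\omega+k^2-1$, so that $\{\Theta=0\}$ is the Fermi sphere. Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\delta_j=\theta^j$ and $u_j=\chi(|\Theta|/\delta_j)$ for $0\le j\le J$, and $u_{-1}=1$. Start from
$$E_{-1}=E,\qquad W_{-1}=U(g,\nu)+\lambda\beta^{3J+3}\tilde U_L,\qquad|\nu|<\theta,\quad|\lambda|<1.$$
*Step $j$* consists of the definitions
$$\begin{gathered}\Gamma_j=(u_{j-1}-u_j)\phi/E_{j-1},\qquad E_j=E_{j-1}-u_j\phi\Sigma_j,\\ \log\mathbb E_{\Gamma_j}e^{W_{j-1}(\psi+\zeta)}=\beta L^3c_j+\bar\psi\Sigma_j\psi+W_j(\psi).\end{gathered}\tag{5.2}$$
Here $W_j$ contains the terms of degree at least $4$. By $U(q)$-invariance, $\Sigma_j$ is a scalar.

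Let $\mathcal Z_j=\prod_pE_j^q\ \mathbb E_{u_j\phi/E_j}e^{W_j}$. For $j\ge0$ the expectation involves finitely many momenta, and $\mathcal Z_j$ is a polynomial in the corresponding values of $E_j$. Zeros among these values therefore cause no difficulty. By (2.4), $\mathcal Z_{j-1}=e^{\beta L^3c_j}\mathcal Z_j$.

With $r_i=10(J-i)+1$, we shall propagate the bounds
$$|\partial^\alpha\Sigma_i|\le\theta^4\delta_i^{1-|\alpha|}\quad\text{for }|\alpha|\le r_i,\tag{5.3}$$
$$|E_i|\le3\theta^{i+2}\quad\text{on the Fermi sphere}.\tag{5.4}$$
Write $E^0=1-e^{-\Theta}$ for the function $E$ at $\nu=0$.

**Lemma 5.4.** *Assume (5.3) and (5.4) for $0\le i<j$.*

*(a) Where $|\Theta|\ge\delta_j/4$, we have $|E_{j-1}/E^0-1|\le C\theta e^{-k^2}$.*

*(b) Let $|\alpha|\le r_j$. For each $t$, the function $(\delta_j\mathbf x)^\alpha\Gamma_j(t,x)$ is a linear combination of lines. The absolute values of the coefficients, summed also over $t$, add up to at most $\theta^{-2}\delta_j^{-1}$.*

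*(c) For $L_0(\beta)\le L\le\infty$, the periodized covariance $\Gamma_j$ has a Gram representation in which $f(t,\cdot)$ and $g(t,\cdot)$ are $\theta^{-2}\delta_j^{1/2}$ times legs.*

The proof is given in Section 5.3.

**Diagrams.** Apply Lemma 2.4 at each step, without performing any integrals. Step $j$ then produces a sum of diagrams. A diagram is a tree whose vertices are kernels of $W_{-1}$ and whose edges carry covariances $\Gamma_i$, $i\le j$. It has one determinant for each application of Lemma 2.4, and some number $n_e$ of external fields.

We unfold the periodization along the tree. Then all positions but one range over $\mathbb Z\times\mathbb R^3$, and only the determinants contain periodized covariances. This defines $\Sigma_j(p)$ for all $p$. It also defines $c_j$ and $\Sigma_j$ for $L=\infty$ and $\lambda=0$.

The *weight* of a diagram is the product of the following factors:

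- the factors $1/s!$ from the cumulant series;
- $\theta^{-n}\int|(W_{-1})_n|(1+\operatorname{diam})^r$ for each vertex of degree $n$;
- $\theta^{-2}\delta_i^{-1}$ for each edge $\Gamma_i$;
- $\theta^{-2}\delta_i^{1/2}$ for each loop field of $\Gamma_i$.

Let $h_j=8^{-j-1}\theta^{-4}$, which is at least $\theta^{-3}$. Define
$$N_j=\delta_j^{-2}\sum_{\text{diagrams of step }j}\text{weight}\cdot\big(h_j\delta_j^{1/2}\big)^{n_e},\qquad N_{-1}=\|W_{-1}\|_{\theta^{-5},r}\le2.$$
For $j\ge1$ the diagrams in $W_{j-1}$ have $n_e\ge4$. Their contribution to $N_{j-1}$ therefore does not increase if $\delta_{j-1}$ is replaced by $\delta_j$.

In step $j$, a new loop field costs at most $h_j\delta_j^{1/2}$. A new edge replaces two such factors by $\theta^{-2}\delta_j^{-1}$. The factor $8^n$ of Lemma 2.4 is absorbed by $h_{j-1}=8h_j$. The powers of $\delta_j$ cancel, and we get inductively
$$N_j\le\sum_{s\ge1}N_{j-1}^s\big(\theta^{-2}h_j^{-2}\big)^{s-1}\le2N_{j-1}\le2^{j+2}.\tag{5.5}$$

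**Values of diagrams.** Assume (5.3) and (5.4) for $i<j$. In a diagram of step $j$, fix the times, the spins, the vectors $e_a$ and the relative positions within each vertex. Decompose the edges by Lemma 5.4(b).

Tensor the Gram vectors with the $e_a$ and with spin vectors, and give each determinant its own orthogonal subspace. The product of the determinants is then a single Gram determinant. What remains is the value of a decorated tree. Plane waves at the external fields factorize along the edges and can be absorbed into the lines. By Lemma 5.3 with $\kappa=1/(4J)$, a diagram with $n_e\le2$ is bounded by its weight, with a factor $\theta^{1/2}$ per slot to spare.

A derivative $(\delta_j\partial_p)^\alpha$ of $\Sigma_j$ inserts $(\delta_j\mathbf x)^\alpha$, where $\mathbf x$ is the difference of the two external points. Write $\mathbf x$ as a sum of at most $n$ displacements across edges and vertices, $n$ being the number of slots. This gives at most $n^{|\alpha|}\le\theta^{-n/2}$ terms. They are controlled by Lemma 5.4(b) and by the power $r\ge|\alpha|+1$ of the diameter. Hence
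$$|c_j|\le N_j,\qquad|\partial^\alpha\Sigma_j|\le N_jh_j^{-2}\delta_j^{1-|\alpha|}\quad(|\alpha|\le r_j),$$
which gives (5.3) for $i=j$. All these quantities are analytic in $(g,\nu,\lambda)$.

The series also represent the logarithms in (5.2). For $j=0$ this follows from (2.6). For $j\ge1$ and finite $L$ the Grassmann algebra is finite-dimensional, so only boundedly many $n_e$ contribute. By Lemma 5.3 and (5.5), the series converges absolutely with $W_{j-1}$ multiplied by any complex number of modulus at most $2$. The exponentiated identity holds for small multiples, and hence for $W_{j-1}$ itself.

**Choice of $\nu$.** Let $L=\infty$ and $\lambda=0$. By isotropy $E_j$ has a constant value $\sigma_j(g,\nu)$ on the Fermi sphere. Starting from $\sigma_{-1}=1-e^\nu$ and $\nu_{-1}=0$, we construct zeros $\nu_j(g)$ of $\sigma_j$ such that
$$|\partial_\nu\sigma_j+1|\le C\theta\qquad\text{on }\ \mathcal D_j=\{|\nu-\nu_j(g)|<\theta^{j+2}\}.$$
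This implies $|\sigma_j|\le2\theta^{j+2}$ on $\mathcal D_j$, and in particular (5.4).

Suppose this has been done up to $j-1$. Then step $j$ can be performed on $\mathcal D_{j-1}$, and there $|\sigma_j-\sigma_{j-1}|\le C\theta^{j+4}$. On the concentric disc of half the radius, Cauchy's estimate gives the bound on $\partial_\nu\sigma_j$, and Rouché's theorem gives a unique zero $\nu_j$. It satisfies $|\nu_j-\nu_{j-1}|\le C\theta^{j+4}$, so $\mathcal D_j$ lies in that smaller disc.

The zero is analytic in $g$ and vanishes at $g=0$. For real $g$ and $\nu$ all kernels are real and even in $x$, so $\sigma_j$ is real. By uniqueness, $\nu_j(g)$ is real for real $g$. We set $\nu(g)=\nu_{J-1}(g)$.

**Finite volume.** Fix $g$ and $\nu=\nu(g)$. We claim that for large $L$ step $j$ can be performed whenever $|\lambda|<\beta^{-3j}$. We also claim that at $\lambda=0$ the quantities $c_j$ and $\Sigma_j$ converge to their values for $L=\infty$, uniformly in $p$.

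Suppose both claims hold for $i<j$. By Schwarz's lemma, for $|\lambda|<\beta^{-3j}$ these $\Sigma_i$ differ from their values at $\lambda=0$, $L=\infty$ by $O(\beta^{-3})+o(1)$. So (5.4) persists, and step $j$ can be performed. At $\lambda=0$ the edges converge in $L^1$, by dominated convergence, and the entries of the determinants converge boundedly. Thus each diagram converges, and the weights give a summable majorant. This proves the claims.

All allowed frequencies satisfy $|\omega|\ge\pi/\beta$, where $u_J=0$. Therefore
$$\mathcal Z_{-1}=\prod_p(E^0)^q\cdot\exp\Big(q\sum_p\log\frac{E_{J-1}}{E^0}+\beta L^3\sum_{j=0}^Jc_j\Big).$$
The first factor is the partition function of the ideal gas at $\mu=1$. By Lemma 5.4(a), this formula provides a logarithm of $\mathcal Z_{-1}$ that is $O(\beta L^3)$. Let $\mathcal P(g)$ be its limit per unit volume at $\lambda=0$. This is the corresponding expression for $L=\infty$, so it is analytic in $g$ and real for real $g$. By Schwarz's lemma, passing to $\lambda=\beta^{-3J-3}$ changes the logarithm by $O(\beta^{-3})$ per unit volume. This gives (5.1). ∎

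### 5.2 Bound on trees (proof of Lemma 5.3)

**Step 1: Creation operators.** We use Euclidean Fermi fields as in [OS73]. On the Fock space over $\mathcal H\oplus\mathcal H$ put
$$\Psi(f\oplus g)=2^{-1/2}\big[a(\bar f\oplus(-\bar g))+a^*(g\oplus f)\big].$$
These operators are linear in their argument. They satisfy $\{\Psi(\xi),\Psi(\xi')\}=0$ and $\{\Psi(\xi)^*,\Psi(\xi')\}=\langle\xi,\xi'\rangle$, so they are the creation operators of a representation of the canonical anticommutation relations.

By Wick's rule, the determinant in $\mathcal I$ is $\pm2^d$ times the vacuum expectation of $\prod\Psi(f_i\oplus0)\prod\Psi(0\oplus g_i)$. The norm of a polynomial in creation operators is the same in every representation. Denoting all legs by $f_i$ from now on, we obtain
$$|\mathcal I|\le2^n\Big\|\int\prod_{\rm edges}K\prod_{\rm legs}a^*(f_i)\prod_{u\ne u_0}dx_u\Big\|.\tag{5.6}$$
The factors may be reordered at the cost of a sign. We may also average over $x_{u_0}$ inside the norm.

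**Step 2: Branches.** A *branch* is a tree as in Definition 5.2, with arbitrary legs and no free slots, in which one additional line joins a slot to a fixed point $y$. Let $B(y)=\int\prod K\prod a^*(f_i)$, with all vertices integrated. We claim that a branch with $n\le R$ slots satisfies
$$\|B(y)\|\le C_n\prod_u(1+D_u).\tag{5.7}$$

We use induction on the number of vertices. Each vertex has an even number of slots, so the number of legs is odd. In $BB^*$, move all annihilation operators to the left. The term without contractions is $-B^*B$. Hence $B^*B+BB^*$ is a sum of at most $C_n$ terms $\pm X_{I'}^*\,\mathsf U\,X_I$. Here $I$ and $I'$ are *nonempty* sets of legs, $\mathsf U$ permutes tensor factors, and for $\Xi$ in the Fock space $\mathcal F$,
$$X_I\Xi=\int\prod K\ \Big(\prod_{i\notin I}a^*(f_i)\,\Xi\Big)\otimes\bigotimes_{i\in I}f_i .$$
Since $\|B\|^2\le\|B^*B+BB^*\|$, it suffices to bound $X_I$.

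Choose $i_0\in I$. For each other $i\in I$, tensoring with $f_i$ is, up to signs, a restriction of the creation operator of $f_i$ in a new orthogonal copy of the Hilbert space. We may therefore assume $I=\{i_0\}$.

Follow the path from $y$ to the slot of $i_0$. At each vertex on it, multiply the creation operators and the smaller branches attached to the slots off the path. This gives an operator valued function of the position, which is uniformly bounded by the induction hypothesis.

Then $X_I\Xi=\pm\int\varphi(x)\otimes f_{i_0}(x)\,dx$, where $\varphi$ arises from $K(\cdot-y)\Xi$ by three kinds of operations:

- multiplication by the bounded functions just described;
- translation between two slots of a vertex $u$;
- convolution with a line.

On $L^2(w_y^2dx;\mathcal F)$ the initial function has norm at most $\|\Xi\|$, the translations have norm at most $(1+D_u)^{1/2}$, and the convolutions are contractions. The function $\varphi$ is supported in a cube of side $nR\le R^2$. The inequality defining a leg remains valid after tensoring with the identity of $\mathcal F$. This proves (5.7).

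**Step 3: Cutting a large tree.** Fix an integer $M>12/\kappa$. We *pin* the root and all vertices with free slots. We also repeatedly choose a vertex, as far from the root as possible, whose remaining subtree has more than $M$ slots. We pin it and discard that subtree. This adds at most $n/M$ pinned vertices, and each component of unpinned vertices has at most $M$ slots.

Fix the positions of the pinned vertices. The operator in (5.6) then factorizes. Legs at pinned vertices, and lines between two pinned vertices, are bounded by $1$.

Each component is attached by a line to its pinned parent, and possibly by further lines to pinned children. Multiply each of the latter by $a^*(e)$, with a new unit vector $e$ orthogonal to everything else. This does not change the norm. It turns the line into a leg, because $\|K\|_2\le1$. The component is now a branch, and (5.7) applies.

Given its nearest pinned ancestor, a pinned vertex ranges over a cube of volume at most $((M+1)R)^3\le R^4$. Therefore
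$$|\mathcal I|\le C_M^n\,R^{4n/M+4n_e}\prod_u(1+D_u).$$
For large $R$ this proves the lemma, except when $n_e=2$ and $n\le M$.

**Step 4: Small trees with two free slots.** Let the free slots belong to the root $u_0$ and to $u_1$. Average $x_{u_0}$ over a cube $Q$ of side $R$. Then $x_{u_1}$ lies in a cube $Q'$ of side $(M+1)R$. Everything attached to the path from $u_0$ to $u_1$ is a leg or a branch, and so acts as a bounded multiplication operator. The lines on the path are contractions on $L^2(dx;\mathcal F)$. Testing with the indicator functions of $Q$ and $Q'$ gives
$$|\mathcal I|\le C_M|Q|^{-1}|Q|^{1/2}|Q'|^{1/2}\prod_u(1+D_u)\le C_M'\prod_u(1+D_u).\qquad∎$$

### 5.3 Bounds on the covariances (proof of Lemma 5.4)

For $|\Theta|\ge\frac12$ we have $E_{j-1}=E$ and $|E^0|\ge c$, which gives (a). For $|\Theta|\le\frac12$ we have $|E^0|\ge c|\Theta|$, and $p$ is within distance $C|\Theta|$ of the Fermi sphere. The function $E_{j-1}-E^0$ is $O(\theta\delta_j)$ on the sphere and has gradient $O(\theta)$. This gives (a) in the remaining region.

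The kernel $\Gamma_0$ decays rapidly, uniformly in $\nu$, and $|\Gamma_0(p)|\le Ce^{-k^2/2}$. So (b) and (c) are immediate for $j=0$. Let $j\ge1$ and $\delta=\delta_j$. By (a) and (5.3),
$$|\partial^\alpha\Gamma_j(p)|\le C\delta^{-1-|\alpha|}\quad(|\alpha|\le r_j+10),\qquad\operatorname{supp}\Gamma_j\subset\{|\Theta|\le\delta/(2\theta)\}.\tag{5.8}$$

Let $\Omega=\{k:|k^2-1|\le\delta/(2\theta)\}$. If $\varphi$ is supported in a ball of radius $\varrho$, then
$$\|\hat\varphi\|_{L^2(\Omega)}^2\le C\theta^{-1}\min\{1,\delta\varrho\}\,\|\varphi\|_2^2.\tag{5.9}$$
This is the trace estimate of [AH76]. To prove it, cover $\Omega$ by six pieces, each of thickness $C\delta/\theta$ in a coordinate direction. Use the Cauchy–Schwarz inequality in that direction and Plancherel's theorem in the other two.

*Proof of (b).* Integrate by parts twice in $\omega$. By (5.8), the function in (b) is $C\theta^{-1}(1+\delta|t|)^{-2}$ times a function $K$ with $\operatorname{supp}\hat K\subset\Omega$ and $|\partial^{\alpha'}\hat K|\le\delta^{-|\alpha'|}$ for $|\alpha'|\le8$.

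Let $\varphi$ be supported in $|x|\le\varrho$, and put $\varrho'=\max\{\varrho,\delta^{-1}\}$. By (5.9) and the identity $x(K*\varphi)=(xK)*\varphi+K*(x\varphi)$,
$$\|K*\varphi\|_2+\frac1{\varrho'}\big\||x|\,(K*\varphi)\big\|_2\le C\theta^{-1/2}(\varrho/\varrho')^{1/2}\|\varphi\|_2.$$
Since $w_0^2\le2\varrho'+|x|^2/\varrho'$, it follows that $\|w_0\,(K*\varphi)\|_2\le C\theta^{-1/2}\varrho^{1/2}\|\varphi\|_2$.

Decompose a general $\varphi$ into $O(\log R)$ dyadic shells and a part supported in $|x|\ge R$. For the last part use $w_0\le R^{1/2}$ and $|\hat K|\le1$. Thus convolution with $K$ has norm at most $C\theta^{-1/2}\log R$ on $L^2(w_0^2dx)$. Applying this to a fixed Schwartz function whose Fourier transform equals $1$ on $\{|k|\le2\}$ gives the same bound for $\|w_0K\|_2$. Also $|K|\le C$.

It remains to localize $K$. We have $|K(x)|\le C(\beta/|x|)^8$. On the cube of side $R$ centred at $Rn$, with $0\ne n\in\mathbb Z^3$, this is at most $CR^{-4}|n|^{-8}$. A function on such a cube that is bounded by $R^{-4}$ is a line. The central piece is $K$ minus all the others, so it inherits the bounds on $K$. Summing over $t$ gives a total of $C\theta^{-3/2}\delta^{-1}\log R\le\theta^{-2}\delta^{-1}$.

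*Proof of (c).* Take $f(\mathbf x)=e^{ip\cdot\mathbf x}|\Gamma_j(p)|^{1/2}$ and $g(\mathbf x)=e^{-ip\cdot\mathbf x}\Gamma_j(p)|\Gamma_j(p)|^{-1/2}$, with the measure $(\beta L^3)^{-1}\sum_p$. At most $\beta\delta/\theta$ frequencies contribute. For $L=\infty$, (5.8), (5.9) and a dyadic decomposition around $y$ give
$$\|f(\mathbf x)\|^2\le C\theta^{-2}\delta,\qquad\Big\|\int\varphi f\Big\|^2\le C\theta^{-1}\|\hat\varphi\|_{L^2(\Omega)}^2\le C\theta^{-2}\delta\log R\ \|w_y\varphi\|_2^2.$$
Here the part of $\varphi$ in $|x-y|\ge R$ is handled using $R^{-1}\le\delta$. The same bounds hold for $g$.

For finite $L$ the integral over $\Omega$ becomes a Riemann sum. The functions $|\hat\varphi|^2$, with $\|\varphi\|_2\le1$ and support in a cube of side $R^2$, are bounded and equicontinuous. So the sums converge uniformly, and (c) follows. ∎

## 6 Energy of the gas

*Proof of Theorem 1.2.* Fix $M$, and let $s\in[s_0,4s_0]$ with $s_0$ small. Choose
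$$\beta=\lceil s_0^{-M}\rceil,\qquad J=2000M,\qquad h=\theta^{-5}\le2s_0^{-1/400}.$$
For $|\nu|<\frac12$ put $z=e^{1+\nu}$ and $\varepsilon=s(1+\nu)^{-1/2}$. Define $U_{j,m}(\nu)$ by the following identity in $s$:
$$\sum_{m<j}s^j(\log s)^mU_{j,m}(\nu)=\sum_{m<j}\sum_\ell z^\ell\varepsilon^j(\log\varepsilon)^mV_{j,m}^{(\ell)}.$$
These interactions are analytic and bounded in $\nu$. They have degree at most $80j$, so $\|U_{j,m}\|_{h,r}\le Cs_0^{-j/5}$. For a fixed integer $M_1$ and small $s_0$, the family
$$U(g,\nu)=\sum_{j\le M_1}\sum_{m<j}g_{j,m}\,s_0^{j/2}\,U_{j,m}(\nu)$$
therefore satisfies the hypotheses of Proposition 5.1. It does not depend on $s$.

Now set $g_{j,m}=s_0^{-j/2}s^j(\log s)^m$, so that $|g_{j,m}|\le s_0^{1/4}$, and take $\nu=\nu(g)$. Let $\tilde U_L$ be the exponent in (3.2) minus $U(g,\nu)$. Use Proposition 4.1 for durations $\ell\le40M_1$ and Proposition 3.1 for the rest. This gives
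$$\|\tilde U_L\|_{h,r}\le Ch^{80M_1}s_0^{M_1}+C\sum_{\ell>40M_1}\big(e^2h^2\varepsilon^{1/40}\big)^\ell+Ce^{-c\beta}\le Cs_0^{4M_1/5}.$$
With $M_1=2M(3J+3)$ this is less than $\beta^{-3J-3}$. Since $\varepsilon\sqrt\mu=s$, equations (2.2), (3.2) and (5.1) yield
$$F(s)=(1+\nu(g))^{-5/2}\,\mathcal P(g)+O(s_0^M).\tag{6.1}$$

The function of $g$ on the right is analytic on the unit polydisc and bounded uniformly in $s_0$. Replacing it by its Taylor polynomial of degree $4M$ costs $O(s_0^M)$. The result is a linear combination of $1$ and of boundedly many functions $s^j(\log s)^m$ with $m<j$. Its constant term is the pressure of the ideal gas, which tends to $q/(15\pi^2)$. Since $M$ is arbitrary, Lemma 2.2 gives an expansion to all orders,
$$F(s)\sim\frac q{15\pi^2}+\sum_{j\ge1}\sum_{m<j}F_{j,m}s^j(\log s)^m.\tag{6.2}$$

By convexity we may invert (2.1). With $\mu=k_F^2y^2$,
$$\frac{e(\rho)}{\rho k_F^2}=\sup_{y>0}\Big[y^2-\frac{6\pi^2}q\,y^5F(k_Fy)\Big].\tag{6.3}$$
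The bracket is concave in $y^2$. As $k_F\to0$ it tends to $y^2-\frac25y^5$, which has the nondegenerate maximum $\frac35$ at $y=1$. We may thus restrict to $\frac12\le y\le2$ and truncate (6.2) at any order.

After truncation the bracket is analytic in $y$ and in the small quantities $k_F^j(\log k_F)^m$, $m<j$, regarded as independent variables. By the implicit function theorem its maximum is analytic in these variables. Taylor expansion of the maximum proves the theorem. ∎

## 7 The first logarithm

The logarithm in the energy comes from the following term in the effective interaction.

**Lemma 7.1.** *All $V_{j,m}$ with $j\le4$ and $m\ge1$ vanish, except that*
$$V_{4,1}=-128\pi(4\pi-3\sqrt3)\,a^4\,O_3.$$

*Proof of Theorem 1.3.* Take $M=5$ in Section 6. By Lemma 7.1, the only logarithm through order $s^4$ in the Taylor polynomial of (6.1) comes from the term linear in $g_{4,1}=s_0^{-2}s^4\log s$.

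At fixed $\beta$, the estimate (2.6) applies to the full covariance $\phi/E$, uniformly in $L$. For small real $g$ it gives
$$\mathcal P(g)=\mathcal P_0(1+\nu(g))+\langle U(g,0)\rangle+O_\beta(|g|^2).$$
Here $\mathcal P_0$ is the pressure of the ideal gas, and $\langle\cdot\rangle$ is the expectation $\mathbb E_{\phi/E}$ per unit volume at $\mu=1$, $L=\infty$. The derivative of $\mu^{-5/2}\mathcal P_0(\mu)$ at $\mu=1$ is $O(\beta^{-1})$, and $|\partial_g\nu(0)|\le1$. So the coefficient of $s^4\log s$ is $z^3\langle V_{4,1}\rangle+O(s_0^{-2}\beta^{-1})$.

Summing over frequencies gives
$$-ze^{-3k^2/2}\,\frac1\beta\sum_\omega\frac\phi E=\frac1{1+e^{\beta(k^2-1)}}.$$
By (4.1) and Wick's rule, $z^3\langle O_3\rangle\to\binom q3(6\pi^2)^{-3}$ as $\beta\to\infty$. Lemma 2.2 and (6.3) now show that there is no other logarithm through fourth order, and that
$$c_{4,1}=-\frac{6\pi^2}qF_{4,1}=\frac{128\pi(4\pi-3\sqrt3)a^4}{q\,(6\pi^2)^2}\binom q3 .$$
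This is the stated value. ∎

### 7.1 Two- and three-body terms (proof of Lemma 7.1)

**Reduction to small smooth potentials.** The estimate (4.2) is uniform in $v$. So each $V_{j,m}$ is a limit, uniformly in $v$, of linear combinations of the $V_\varepsilon$.

Test the kernels against compactly supported continuous functions, and use Remark 3.3 and the Feynman–Kac formula. It follows that $V_{j,m}$ is continuous under increasing limits of $v$ and under bounded almost everywhere limits. For potentials $\lambda v$ with $v\ge0$ bounded, it is analytic in $\operatorname{Re}\lambda>0$.

The scattering length has the same properties. For increasing limits this follows from Definition 1.1. For bounded potentials it follows from
$$8\pi a(\lambda v)=\lambda\big\langle v^{1/2},\big(1+\lambda v^{1/2}(-2\Delta)^{-1}v^{1/2}\big)^{-1}v^{1/2}\big\rangle.$$
It therefore suffices to treat small multiples of a smooth potential $v\ge0$.

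**Two particles.** The quartic part of $V_\varepsilon$ consists of the kernels of the two-body operators $\frac12A^{1/4}(e^{-H_2^\varepsilon}-A)^nA^{1/4}$, $n\ge1$, where $A$ acts on both particles. In the relative coordinate let $G_s=(-2\Delta+s)^{-1}$ and $(T_\varepsilon f)(x)=v(x)^{1/2}f(\varepsilon x)$. Then
$$(-2\Delta+v_\varepsilon+s)^{-1}=G_s-\varepsilon\,G_sT_\varepsilon^*\big(1+v^{1/2}G_{\varepsilon^2s}v^{1/2}\big)^{-1}T_\varepsilon G_s.$$
The kernel of $G_{\varepsilon^2s}$ is $e^{-\varepsilon\sqrt{s/2}\,|x-y|}/(8\pi|x-y|)$, and for small $v$ the inverse is a Neumann series.

After multiplication by $A^{1/4}$ on both sides, the resolvent is thus smooth in $\varepsilon\in[0,1]$ in operator norm. Its derivatives are polynomially bounded on the rays $1+e^{\pm3\pi i/4}\mathbb R_+$. Integration against $e^{ts}$ along these rays shows that $A^{1/4}e^{-tH_2^\varepsilon}A^{1/4}$ is smooth in $\varepsilon\in[0,1]$ for $t\ge1$.

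Expanding the $n$th power above, we conclude that the quartic part of (4.2) has no logarithms. Apply Remark 4.3 and Lemma 4.2 successively for $j=2,3,4$. They show that the only logarithm through fourth order is $V_{4,1}=\kappa O_3$, for some number $\kappa$.

**Three particles.** To find $\kappa$ we may assume $q\ge3$. For three distinguishable particles in $\mathbb R^3$, let $H_0$ be the kinetic energy, $v_\alpha$ the three pair potentials and $H=H_0+\sum v_\alpha$. Put
$$\mathcal J(t)=\int_{\mathbb R^6}\Big(e^{-tH}1-\sum_\alpha e^{-t(H_0+v_\alpha)}1+2\Big)(0,x_2,x_3)\,dx_2\,dx_3.$$
By (3.3), $V_\varepsilon^{(3)}$ evaluated on constant fields is $\varepsilon^6\mathcal J(\varepsilon^{-2})$ times $O_3$ evaluated on the same fields. So (4.2) shows that $\mathcal J(t)+\frac\kappa2t\log t$ is a combination of $t^{5/2},t^2,t^{3/2}$, up to $O(t)$. Consequently, as $s\to0$,
$$s^2\int_0^\infty e^{-st}\mathcal J(t)\,dt=\sum_{i=1}^3b_is^{-i/2}-\kappa\log s^{-1/2}+O(1).\tag{7.1}$$

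We compute the left side by Faddeev's decomposition. The integrals that appear are those of the formal calculations [Wu59; HF00]. Let
$$\varphi=1-s(H+s)^{-1}1,\qquad\varphi_\alpha=(H_0+s)^{-1}v_\alpha(1-\varphi),\qquad K_\alpha=(H_0+v_\alpha+s)^{-1}v_\alpha.$$
Then $\varphi=\sum\varphi_\alpha$ and $\varphi_\alpha=K_\alpha(1-\sum_{\alpha'\ne\alpha}\varphi_{\alpha'})$. The $K_\alpha$ preserve positivity, and $0\le\varphi_\alpha\le K_\alpha1$. By iteration, the left side of (7.1) is
$$\mathcal J_2-\mathcal J_3+\mathcal J_4+O(\mathcal J_5),\qquad\mathcal J_n=s\sum_{\alpha_i\ne\alpha_{i+1}}\int_{\mathbb R^6}K_{\alpha_1}\cdots K_{\alpha_n}1.$$

Let $t_s(k,k')$ be the matrix element of $v-v(-2\Delta+v+s)^{-1}v$ between plane waves. The Born series and the kernel of $G_s$ give
$$|t_s(k,k')|\le C(1+|k-k'|)^{-10},\qquad t_s(k,k')=8\pi a\big(1+a\sqrt{s/2}\big)+O(s+k^2+k'^2).$$
Let $p_i$ be the momentum of the particle outside the pair $\alpha_i$. Each of the $3\cdot2^{n-1}$ terms of $\mathcal J_n$ equals
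$$\int\frac{\prod_{i=1}^nt_{s+3p_i^2/2}\big(p_{i-1}+\frac12p_i,\ \pm(p_{i+1}+\frac12p_i)\big)}{\prod_{i=1}^{n-1}\big(s+p_i^2+p_{i+1}^2+|p_i+p_{i+1}|^2\big)}\ \prod_{i=2}^{n-1}\frac{dp_i}{(2\pi)^3}$$
for some choice of signs, where $p_0=p_1=p_n=p_{n+1}=0$. The numerator is $O((1+\max|p_i|)^{-10})$. We treat the four cases in turn.

- $\mathcal J_2=6\,t_s(0,0)^2/s$ is a combination of $s^{-1}$ and $s^{-1/2}$, up to $O(1)$.

- $\mathcal J_5=O(1)$, because the integrations over $p_2$ and $p_4$ each give at most $C|p_3|^{-1}$.

- In $\mathcal J_3$ the numerator is $(8\pi a)^3\big(1+2a\sqrt{s/2}+a\sqrt{s/2+3p_2^2/4}\big)+O(s+p_2^2)$. Hence, for some constant $b'$,
$$\mathcal J_3=\frac{b'}{\sqrt s}+12(8\pi a)^3a\,\frac{\sqrt3}2\int_{\sqrt s\le|p|\le1}\frac{dp}{(2\pi)^3\,4|p|^3}+O(1)=\frac{b'}{\sqrt s}+384\sqrt3\,\pi a^4\log s^{-1/2}+O(1).$$

- In $\mathcal J_4$ the numerator may be replaced by $(8\pi a)^4$ near the origin, and at $s=0$ the denominator is homogeneous of degree $6$. Passing to position space gives
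$$\int\frac{dp'}{(2\pi)^3}\,\frac1{p'^2(p^2+p'^2+p\cdot p')}=\frac{\arctan(1/\sqrt3)}{2\pi|p|}=\frac1{12|p|}.$$
Therefore
$$\mathcal J_4=\frac{24(8\pi a)^4}8\int_{\sqrt s\le|p|\le1}\frac{dp}{(2\pi)^3\,12|p|^3}+O(1)=512\pi^2a^4\log s^{-1/2}+O(1).$$

Comparison with (7.1) gives $-\kappa=(512\pi^2-384\sqrt3\,\pi)a^4=128\pi(4\pi-3\sqrt3)a^4$. ∎
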